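\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{scholium}[theorem]{Scholium}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Recognizing doubly slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a knot in $S^3$ is a cross-section of a locally flat unknotted $2$-sphere in $S^4$. The word problem is encoded in a family of $2$-knots, and each of these is given a cross-section which remembers enough of its group. The obstruction comes from extending unitary representations over the two sides of a branched cover.
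\end{abstract}

\maketitle

\section{Introduction}

Our $4$-manifolds are topological unless they are called smooth, and surfaces in them are locally flat. A knot $K\subset S^3$ is \emph{doubly slice} if it is the transverse intersection of the equator of $S^4$ with an unknotted $2$-sphere. In 1962 Fox asked which slice knots arise in this way \cite{Fox}. Obstructions have been drawn from the Seifert form \cite{Sumners}, from Casson--Gordon invariants \cite{GL}, and from $L^2$-signatures \cite{Kim,KK}, and the question has been worked through for small knots \cite{LM}. Our main result is that it has no algorithmic answer.

\begin{mainthm}
There are a finitely presented group $G$ with unsolvable word problem and an algorithm which converts a word $w$ into a diagram of a topologically slice knot $K_w\subset S^3$, so that $K_w$ is doubly slice if and only if $w=1$ in $G$. In particular, it is undecidable whether a knot is doubly slice.
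\end{mainthm}

\noindent\emph{Remark.} Every $K_w$ is a cross-section of a $2$-knot with trivial Alexander module, so the Seifert form gives no information. The slice disks come from Freedman's theory. We make no claim about smooth double sliceness, or about deciding sliceness itself.

The closest earlier result is that of MacManus and Vankov \cite{MV}. Building on work of Ren, they showed that triviality of balanced presentations is undecidable, and hence that $S^4$ is topologically unrecognizable. There the $4$-manifold is the input. In Fox's problem the input is $3$-dimensional, and a negative answer must exclude every pair of slice disks.

Section 2 encodes the word problem in a homology $S^1\times S^3$. Section 3 cuts such a manifold into two well chosen halves, and Section 4 arranges that the cut is $0$-surgery on a knot in $S^3$. Section 5 contains an extension lemma for unitary representations, and Section 6 proves Theorem \ref{main}.

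We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. The commutator subgroup of a group $\Gamma$ is $\Gamma'$, and $\gamma_k\Gamma$ is its lower central series. A \emph{weight element} is one which normally generates. $M_K$ denotes $0$-surgery on $K$.

\section{Encoding the word problem}

Let $G=\gp{x_1,\dots,x_k\mid R_1,\dots,R_n}$ be Kharlampovich's \emph{solvable} group with unsolvable word problem \cite{Kh}. We need the following facts about countable sofic groups \cite{CD,ES,Pa}. Solvable groups and residually finite groups are sofic. Soficity is preserved by direct products, by extensions with finite quotient, and by amalgams and HNN extensions over amenable subgroups. A sofic group embeds in a quotient of a product $\prod_iU(d_i)$ of unitary groups, namely a metric ultraproduct.

\begin{theorem}\label{family}
From $w$ one can compute a smooth closed $4$-manifold $Z$ with the homology of $S^1\times S^3$, and a weight element $\tau$ of $\Pi=\pi_1Z$, so that $\Pi'$ is perfect and:
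\begin{enumerate}
\item if $w=1$ in $G$, then $\Pi\cong\Z$;
\item if $w\ne1$ in $G$, there is a homomorphism $\rho$ from $\Pi$ to a sofic group with $\rho(\tau)^3=1$ and $\rho(\Pi')\neq1$.
\end{enumerate}
\end{theorem}

We use Ren's idea, described and developed in \cite[\S4]{MV}, of storing the relators of $G$ in commuting subgroups permuted by an affine group modulo the square of a prime. We need a weight element and a sofic quotient as well, so we give a separate construction, in which the long relator is a square. The first lemma is a variant of the Neumann--Neumann embedding \cite{NN}; compare \cite[Proposition 3.2]{MV}.

\begin{lemma}\label{words}
Let $s>2^{k+4}$ be prime. There are $\xi_1,\dots,\xi_{k+2}\in(\Z/s*\Z/s)'$ with the following property. Given elements $x_1,\dots,x_{k+2}$ of a solvable group $G^+$, there is a homomorphism $\phi$ from $\Z/s*\Z/s$ to a solvable overgroup of $G^+$ with $\phi(\xi_i)=x_i$ and $\ker\phi\subset(\Z/s*\Z/s)'$.
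\end{lemma}

\begin{proof}
Embed $G^+$ as the constant functions in $J=(G^+)^{\Z}\rtimes\gp{j_0}$. Then $x_i=[j_i,j_0]$ for some $j_i\in J$. In $J^s\rtimes\gp h$, with $h$ the cyclic shift, let $f\in J^s$ have coordinate $j_i$ in position $2^i$ for $0\le i\le k+2$. Choose its coordinate in position $2^{k+3}$ so that $(hf)^s=1$, and let the others be trivial. Send the two generators to $h$ and $hf$.

Let $f_i$ be the shift of $f$ which moves position $2^i$ to $0$. For $i>0$ the supports of $f_i$ and $f_0$ meet at most in $0$. So $[f_i,f_0]$ is $x_i$, placed in position $0$. This commutator is a fixed word $\xi_i$ in $h$ and $hf$. Finally, take the product with the abelianization map.
\end{proof}

Fix such a prime $s\equiv1\pmod 3$, and a prime $\ell>\max(s,n+1)$ with $\ell\equiv7\pmod{12}$ and $\ell\equiv2\pmod s$. Let $\kappa$ have order $3s^2$ modulo $s^3$ and generate the squares in $(\Z/\ell^6)^\times$. Its order $N$ modulo $s^3\ell^6$ is odd. Note that
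\begin{equation}\label{kappa}
(\Z/\ell^2)^\times=\pm\gp\kappa,\qquad \kappa^j\equiv1\ (\mathrm{mod}\ \ell)\ \Longrightarrow\ \kappa^j\equiv1\ (\mathrm{mod}\ s).
\end{equation}
Choose $m>0$ with $m(\kappa-1)\equiv1\pmod{s^3\ell^6}$, and put
\[
A_0=\gp{e,\mu,a\mid e^N=1,\ e^\mu=e^{-1},\ (a^m)^e=a^{m+1}},\qquad E=\gp e.
\]
Here $a$ has order $(m+1)^N-m^N$, a multiple of $s^3\ell^6$, and $\gp{a,e}=\gp a\rtimes E$. No nontrivial power of $a$ commutes with $e$.

Set $q_1=s$ and $q_2=\ell^2$. Let $\alpha_i\in\gp a$ have order $q_i^3$, so that $\alpha_i^e=\alpha_i^\kappa$. Let $g_i\in E$ be the element of order $q_i^2$ which raises $\alpha_i$ to the power $1+q_i$ and commutes with $\alpha_{3-i}$. Put $\beta_i=\alpha_i^{q_i}$, $\epsilon_i=\beta_i^{q_i}$ and $p_i=g_i^{q_i}$. Then
\begin{equation}\label{basic}
g_i^{\alpha_i}=g_i\beta_i^{-1},\quad g_i^{\beta_i}=g_i\epsilon_i^{-1},\quad p_i^{\alpha_i}=p_i\epsilon_i^{-1},\quad [g_i,\epsilon_i]=[p_i,\beta_i]=1.
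\end{equation}
Write $g=g_1g_2$, and define $p$, $\alpha$, $\epsilon$ likewise. Attach a trefoil group along $g$:
\[
A=\gp{A_0,b\mid gbg=bgb},\qquad y=(gb)^3 .
\]
Then $y$ commutes with $g_1$ and $g_2$, and $H_1(A)\cong\Z$ is generated by $\mu$.

Let $\sigma=\epsilon_2$, and for $x\in\Z/\ell^2$ let $z_x=\epsilon_1^{\mu\sigma^x}$. These elements commute with $g_1$ and $g_2$, and
\begin{equation}\label{affine}
z_x^s=1,\qquad z_x^\sigma=z_{x+1},\qquad z_x^e=z_{\kappa x}^{1/\kappa}.
\end{equation}
For $c\in\Z/\ell$ let $B_c=\gp{z_x: x\equiv c \bmod \ell}$. Evaluate the words $\xi_i$ at $(z_0,z_\ell)$, and put
\[
\zeta_x=\Big(\prod_{j=0}^{(\ell-3)/2}\xi_{k+2}^{\,e^j}\Big)^{\sigma^x},\qquad u=\prod_{j=0}^{\ell-1}\zeta_{j\ell},\qquad v=\prod_{j=0}^{\ell-1}\zeta_{j\ell}^{\,j\ell}.
\]
Let $r_c=R_{c-1}(\xi_1,\dots,\xi_k)$ for $2\le c\le n+1$, and $r_c=1$ otherwise. Thus $u,v,r_c\in B_0$. Finally define
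\begin{gather*}
W_1=\mu\sigma\mu^{-1},\qquad W_2=\prod_{c=0}^{\ell-1}(vu^cr_c)^{\sigma^c},\qquad f_i=\beta_iW_i,\\
\omega=\alpha_2\,f_1^{-1}\mu y\,f_2\,\alpha_1,\qquad \theta=[w(\xi_1,\dots,\xi_k),\xi_{k+1}].
\end{gather*}
Both $W_i$ commute with $g_1$ and $g_2$, and $\omega$ generates $H_1(A)$.

\begin{lemma}\label{parse}
The quotient $A/\nc\omega$ is trivial. If $w=1$ in $G$, then $\theta=1$ in $A/\nc{\omega^2}$.
\end{lemma}

\begin{proof}
Let $T=f_1^{-1}\mu yf_2$, so that $\omega$ is conjugate to $T\alpha$. By \eqref{basic}, $T$ inverts $p$ and
\begin{equation}\label{swap}
p^{T\alpha}=p^{-1}\epsilon .
\end{equation}
Suppose $\omega=1$. Then $p^2=\epsilon$, so $p\in\gp a$, and \eqref{basic} gives $\epsilon=1$. Hence $W_1=W_2=1$ and $\mu y\in\gp a$. As $\mu y$ inverts $g$, which has odd order, $g\in\gp a$. Since $g$ commutes with $e$, it is trivial. So $b=y=1$ and $\mu\in\gp a$. The same reasoning now gives $e=1$, and then $a=\mu=1$.

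Now suppose only that $\omega^2=1$. Applying \eqref{swap} twice shows that $T\alpha$ commutes with $\epsilon$. So $T$ commutes with $\epsilon_1$ and $\epsilon_2$, and therefore so do
\[
g_1^{T^{-1}}=(g_1^{f_1})^{-1}=g_1^{-1}\epsilon_1^{W_1}\qquad\text{and}\qquad g_2^{T}=(g_2^{f_2})^{-1}=g_2^{-1}\epsilon_2^{W_2}.
\]
Thus $[\epsilon_i,\epsilon_i^{W_i}]=1$ for $i=1,2$.

For $i=1$ this reads $[z_0,z_1]=1$. By \eqref{kappa} and \eqref{affine}, the subgroups $B_c$ commute with one another. So an element of their product has a component in each $B_c$, well defined modulo the center of $B_c$.

For $i=2$ it says that $V=(W_2^\sigma)^{-1}W_2$ commutes with $\sigma$. For $1\le c\le\ell-1$ the component of $V$ in $B_c$ is $(r_{c-1}^{-1}ur_c)^{\sigma^c}$. So $r_{c-1}^{-1}ur_c$ is independent of $c$ modulo the center of $B_0$. Since $r_0=r_1=1$, induction shows that every $r_c$ is central in $B_0$. If $w=1$ in $G$, then $w(\xi_1,\dots,\xi_k)$ is also central, and $\theta=1$.
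\end{proof}

\begin{lemma}\label{model}
If $w\neq1$ in $G$, then $A$ maps to a sofic group in which $\omega$ has order $2$ and $\theta$ has infinite order.
\end{lemma}

\begin{proof}
We first realize the $z_x$, then $A_0$, and last $\omega$ and $b$.

Apply Lemma \ref{words} to $G^+=(\Z\wr G)\times\Z/\ell^2$, with $x_{k+1}$ generating $\Z$ and $x_{k+2}$ generating $\Z/\ell^2$. The group $\gp\sigma\rtimes E$ acts by \eqref{affine} on the free product of the groups $\gp{z_x}\cong\Z/s$. Extend $\phi$ from $\gp{z_0}*\gp{z_\ell}$ to this free product by killing the other letters. Let $B$ be the quotient by the intersection of all translates of $\ker\phi$. It is solvable, its abelianization is $(\Z/s)^{\ell^2}$, and $[z_x,z_{x'}]=1$ in $B$ when $x\not\equiv x'\pmod\ell$.

By \eqref{kappa}, and because $-1$ is not a square modulo $\ell$, an element of $\gp\sigma\rtimes E$ preserving $\{0,\ell\}$ fixes $z_0$ and $z_\ell$. Every other translate of $\phi$ kills $\gp{z_0,z_\ell}'$. So the image of this commutator subgroup in $B$ is a copy of its image under $\phi$, and its translates generate their direct product. It follows that $r_c=1$ in $B$, that $\theta$ has infinite order, and that the $\zeta_x$ are a basis of a subgroup $(\Z/\ell^2)^{\ell^2}$ with $\zeta_x^e=\zeta_{\kappa x}$. Hence in $L=B\rtimes(\gp\sigma\rtimes E)$,
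\[
W_2=\prod_x\zeta_x^{\,x},\qquad \sigma^{W_2}=\sigma V,\qquad V=\prod_x\zeta_x .
\]
The element $V$ has order $\ell^2$ and commutes with $\sigma$ and $E$.

Let $S=\gp{z_{\kappa^j}:j\in\Z}\subset B$. By \eqref{kappa} there is a homomorphism $\chi:S\to\Z/s$ with $\chi(z_{\kappa^j})=\kappa^j$, and by \eqref{affine} it is $E$-invariant. Take a copy $\tilde S$ of $S$, on which $e$ acts as $e^{-1}$ acts on $S$. Let $\tilde x\in\tilde S$ raise $\beta_1$ to the power $1+s\chi(x)$, let $V$ raise $\beta_2$ to the power $1+\ell^2$, and put
\[
C_1=\gp{\alpha_1}*_{\gp{\beta_1}}(\gp{\beta_1}\rtimes\tilde S),\qquad C_2=\gp{\alpha_2}*_{\gp{\beta_2}}(\gp{\beta_2}\rtimes\gp V).
\]
Amalgamate $(C_1\times C_2)\rtimes E$ with $\gp a\rtimes E$ along $\gp\alpha\rtimes E$, and with $L$ along $(\gp\sigma\times\gp V)\rtimes E$. Then adjoin a stable letter $\mu$ for the isomorphism
\[
(\gp{\epsilon_1}\times\tilde S)\rtimes E\to(\gp{z_0}\times S)\rtimes E,\qquad \epsilon_1\mapsto z_0,\quad \tilde x\mapsto x,\quad e\mapsto e^{-1}.
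\]
The result is sofic and receives $A_0$. In it $\epsilon_1^{W_1}=\tilde z_1$.

Put $d_i=g_i^{f_1\alpha_2^{-1}}$ and $\delta_i=g_i^{f_2\alpha_1}$. By \eqref{basic},
\[
d_1=g_1\tilde z_1^{-1},\qquad \delta_1=g_1\beta_1^{-1},\qquad d_2=g_2\beta_2,\qquad \delta_2=g_2(\sigma V)^{-1}.
\]
These four elements commute, because $\tilde z_1$ acts on $\beta_1$ as $g_1$ does and $V$ acts on $\beta_2$ as $g_2$ does. Both $d_i$ and $\delta_i$ have order $q_i^2$, and their $q_i$-th powers generate $\gp{p_i,\epsilon_i}\cong(\Z/q_i)^2$. So they are a basis of a group $D\cong(\Z/q_1^2)^2\times(\Z/q_2^2)^2$. Amalgamate along $D$ with $D\rtimes\gp{\omega_0}$, where the involution $\omega_0$ exchanges $d_i$ and $\delta_i^{-1}$.

Define $y_0$ by $\omega_0=\alpha_2f_1^{-1}\mu y_0f_2\alpha_1$. Then $\mu y_0$ inverts each $g_i$, so $y_0$ commutes with $g$. Its exponent sum in $\mu$ is $-1$, so it has infinite order. Let $o$ be the order of $g$. The group $\gp{g,b\mid gbg=bgb,\ g^o=1}$ contains the group of the Brieskorn manifold $\Sigma(2,3,o)$ with finite index. It is therefore residually finite, and $y$ has infinite order in it \cite{MilnorB}. Amalgamate with this group along $\gp g\times\gp y\cong\gp g\times\gp{y_0}$. Now $A$ maps in, with $\omega\mapsto\omega_0$.
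\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
The $2$-twist spin of the $(2,N)$ torus knot has group $E\rtimes\gp\mu$. The $3$-twist spun trefoil has group $Q_8\rtimes\gp\nu$, with $\nu$ a meridian \cite{Zeeman}. Let $\iota$ be the central involution of $Q_8$, and put
\[
\Pi=\big(A*(Q_8\rtimes\gp\nu)*\gp\tau\big)\big/\big(\iota^\tau=\omega,\ \nu=[\theta,\tau]\big).
\]
(Knot groups which split over finite subgroups go back to \cite{GM}.) Surger $S^4$ along each of the two $2$-knots, and take the connected sum of the results with three copies of $S^1\times S^3$, for $a$, $b$ and $\tau$. Surgery on four circles, for the four remaining relations, gives a manifold $Z$ with group $\Pi$ and Euler characteristic $0$. As $H_1(\Pi)\cong\Z$, it is a homology $S^1\times S^3$.

If $\tau=1$ or $\theta=1$, then $\nu=1$, so $Q_8$ dies, $\omega=1$, and $A$ dies. With Lemma \ref{parse}, this shows that $\tau$ is a weight element and proves (1). The first two free factors map into $\Pi'$ and normally generate it. In $\Pi'/\Pi''$ the commutator $\iota$ vanishes, hence so do $\omega$, all of $A$, and $\nu$. So $\Pi'$ is perfect.

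For (2), let $\Gamma$ be the group of Lemma \ref{model}. Map $A$ to coordinate $0$ of $\Gamma\wr\Z/3$, and $\tau$ to the shift. Then $[\theta,\tau]$ has infinite order and occupies two coordinates, while the involution $\omega^{\tau^{-1}}$ occupies the third. Amalgamate with $Q_8\rtimes\gp\nu$ along $\gp\nu\times\gp\iota$.
\end{proof}

\section{Trading handles}

Suppose $\Gamma$ is finitely generated, with weight element $\tau$ and $H_1(\Gamma)\cong\Z$. Write $\widehat\Gamma$ for the commutator subgroup of $\Gamma/\nc{\tau^{15}}$. It is the finitely generated quotient of $\Gamma'$ by the relations $x^{\tau^{15}}=x$. For a knot group, it is the group of the $15$-fold branched cover.

Fix a finitely generated free group $F$ and an epimorphism $F\to\widehat\Pi$. Let $\Pi_2=\Pi*_{\gp\tau}\Pi$, which folds onto $\Pi$.

\begin{theorem}\label{split}
There is a smooth homology $S^1\times S^3$, $Z_2=X\cup_MY$, with fundamental group $\Pi_2$, such that:
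\begin{enumerate}
\item $X$ and $Y$ are homology circles, and $\pi_1M$ maps onto both $G_X=\pi_1X$ and $G_Y=\pi_1Y$;
\item the image $P$ of $\pi_1M$ in $G_X\times G_Y$ has a weight element $\tau$ lying over $\tau\in\Pi_2$;
\item the maps $\widehat G_X\to\widehat\Pi$ and $\widehat G_Y\to\widehat\Pi$ lift to homomorphisms $\lambda_X$ and $\lambda_Y$ into $F$.
\end{enumerate}
\end{theorem}

We begin by finding a group with the lifting property (3).

\begin{lemma}\label{perfect}
If $Q\to Q_0$ is onto with solvable kernel, and $Q_0$ is finitely generated and perfect, then some finitely generated perfect subgroup of $Q$ maps onto $Q_0$.
\end{lemma}

\begin{proof}
By induction we may assume the kernel is abelian. Lift generators to $g_i\in Q$ and write $g_i=m_ih_i$, where $m_i$ is in the kernel and $h_i=w_i(g)$ is a product of commutators. Let $I$ be the augmentation ideal of $\Z Q_0$. It is finitely generated and $I^2=I$. So $C=\sum Im_i$ is a finitely generated module with $IC=C$. Modulo $C$ the $m_i$ are central, so $h_i\equiv w_i(h)$. Hence the $h_i$ and $C$ generate the required subgroup.
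\end{proof}

\begin{lemma}\label{lift}
There are a finitely generated group $H$ with weight element $\tau$ and an epimorphism $H\to\Pi$ preserving $\tau$, such that $\widehat H\to\widehat\Pi$ lifts to $F$.
\end{lemma}

\begin{proof}
Let $R=\ker(F\to\widehat\Pi)$. Embed $\Pi/\nc{\tau^{15}}$ in $\widehat\Pi^{15}\rtimes\Z/15$, sending $x\in\widehat\Pi$ to $(x^{\tau^j})_j$ and $\tau$ to the shift. We work in $F^{15}\rtimes\Z/15$.

Let $\zeta=e^{2\pi i/15}$. For $r\in R$ and $\psi\in\operatorname{Hom}(\Z[\zeta],\Z)$, put $r^\psi=(r^{\psi(\zeta^j)})_j$. Since $1-\zeta$ is a unit, $\tau$ is a weight element of the group generated by $\tau$ and the $r^\psi$, for any fixed $r$. Let $T$ be generated by all the $r^\psi$. For $0<j<15$ the elements $1,\zeta^j$ are part of a basis of the direct summand $\Z[\zeta^j]\subset\Z[\zeta]$. So some $\psi_j$ has $\psi_j(1)=1$ and $\psi_j(\zeta^j)=0$. The iterated commutator $[r_1^{\psi_1},\dots,r_{14}^{\psi_{14}}]$ equals $[r_1,\dots,r_{14}]$ in coordinate $0$ and is trivial elsewhere. Hence $T\supset(\gamma_{14}R)^{15}$.

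By Lemma \ref{perfect}, generators of $\widehat\Pi$ have finitely many lifts $b_i\in F^{15}$ which generate a perfect group modulo $(\gamma_{14}R)^{15}$. So the quotient of $\gp{\tau,b_i,T}$ by the normal closure of $\tau$ is perfect. It is also nilpotent: it is the image of $\gp{\tau,b_i,T}\cap R^{15}$, and $T$ dies in it. Hence it is trivial. Expressing the $b_i$ as products of conjugates of $\tau$ involves only finitely many $r$. Let $H_0$ be generated by $\tau$, the $b_i$, and the $r^\psi$ for these $r$. It has weight element $\tau$ and maps onto $\Pi/\nc{\tau^{15}}$.

Let $H$ be the fiber product of $H_0$ and $\Pi$ over $\Pi/\nc{\tau^{15}}$. The kernel of $H\to H_0$ is normally generated by $(\tau,\tau)^{15}$, so $H$ is finitely generated with weight element $(\tau,\tau)$. Coordinate $0$ of $F^{15}$ gives the lift.
\end{proof}

We now trade handles between the two sides of a hypersurface, in the sense of \cite[\S3]{AF}. The bookkeeping and the double slides follow the proof of the cork theorem \cite{CFHS,Kirby}.

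Consider a handle decomposition of a closed oriented $4$-manifold with group $\pi$, having one $0$-handle and one $4$-handle. The $1$-handles and the dual $1$-handles give free groups $F_+$ and $F_-$ mapping onto $\pi$, with kernels $K_\pm$. Orient the core and co-core of each $2$-handle to meet positively, and base the attaching and belt circles by a common path. This gives the handle a \emph{label} $(u,v)\in K_+\times K_-$. The $u$'s normally generate $K_+$, and the $v$'s normally generate $K_-$. The following moves are available.
\begin{itemize}
\item \emph{Rebasing} replaces $(u,v)$ by $(u^{g_+},v^{g_-})^{\pm1}$, for any $g_\pm\in F_\pm$ with the same image in $\pi$. Indeed, the group of the exterior of the attaching link maps onto $F_+$ and $F_-$ with pushout $\pi$, and so onto their fiber product.
\item A \emph{slide} replaces $(u_1,v_1),(u_2,v_2)$ by $(u_1u_2,v_1),(u_2,v_2v_1^{-1})$. The order of the factors is immaterial, by rebasing.
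\item A \emph{birth} adds a generator $x\in K_+$ to $F_+$ and a handle $(x,1)$, or a generator $x\in K_-$ to $F_-$ and a handle $(1,x)$.
\end{itemize}
Any division of the $2$-handles into $X$-handles and $Y$-handles splits the manifold into $2$-handlebodies $X$ and $Y$. The relators of $\pi_1X$ are the $u$'s of the $X$-handles, and those of $\pi_1Y$ are the $v$'s of the $Y$-handles.

\begin{proof}[Proof of Theorem \ref{split}]
Let $H^*$ be the amalgam of two copies of $H$ along the preimage of $\gp\tau\subset\Pi$. It is finitely generated, has weight element $\tau$, maps onto $\Pi_2$, and folds onto $H$. Call a splitting of a manifold with group $\Pi_2$ \emph{lifted} if $\pi_1X\to\Pi_2$ and $\pi_1Y\to\Pi_2$ have been lifted to $H^*$. Write $J_\pm$ for the kernels of the resulting maps $F_\pm\to H^*$.

\emph{A lifted splitting exists.} Take a handle decomposition of $Z$ with labels $(u_i,v_i)$, in which $\tau$ is a generator of both $F_\pm$. Lift $F_\pm\to\Pi$ to $H$, preserving $\tau$. The mirror image $\overline Z$ has labels $(\bar u_i,\bar v_i^{-1})$. In $Z\,\sharp\,\overline Z$, one slide for each $i$ produces the labels
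\[
(\bar u_iu_i^{-1},\bar v_i^{-1})\qquad\text{and}\qquad(u_i^{-1},v_i^{-1}\bar v_i).
\]
Give the first handle to $X$ and the second to $Y$. Surger a circle in $X$ representing $\bar\tau\tau^{-1}$. This adds two $X$-handles, with relators $\bar\tau\tau^{-1}$ and $1$. The result is a homology $S^1\times S^3$, $Z_2$, with group $\Pi_2$, and the relators of both sides hold in $H^*$.

By births we may make $F_\pm\to H^*$ onto. Each new handle is given to the side on which its relator is trivial, and the new generator may then be sent to any element of $\ker(H^*\to\Pi_2)$.

\emph{The sides can be made homology circles.} Any $j\in J_+$ can be added as a relator of $X$. To do so, create a handle $(1,x)$, send $x$ to $1\in H^*$, slide this handle over the others until its first entry is $j$, and give it to $X$. The other $v$'s change only by conjugates of $x^{\pm1}$, so the splitting remains lifted. The same applies to $J_-$ and $Y$.

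Since $H_1(H^*)\cong\Z$, we can add relators to $Y$ until $H_1(Y)\cong H_1(Z_2)$. Then $H_i(Z_2,Y)=0$ for $i\le2$, so by duality $H_2(X)=0$ and $H_1(X)$ is free. Add relators to $X$ representing a basis of $\ker(H_1(X)\to\Z)$. Now $X$ is a homology circle carrying $H_1(Z_2)$, and by duality so is $Y$.

\emph{The element $\tau$ can be made a weight element on each side.} We claim that the relators of $X$ can be multiplied by arbitrary elements of $K_+'$ without changing $\pi_1Y\to H^*$. For each $X$-handle, create a $Y$-handle $(1,x)$ and slide it over that $X$-handle. This leaves $\pi_1Y$ unchanged, and the $u$'s of the $Y$-handles now normally generate $K_+$. Slide an $X$-handle over a $Y$-handle $(u,v)$, rebase the latter by $(k,1)$ with $k\in K_+$, and slide back. The two changes in $v$ cancel, and the relator of the $X$-handle is multiplied by $u(u^k)^{-1}$. Since $u$ may first be conjugated or inverted, such elements generate $K_+'$. This proves the claim.

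The relators $r_i$ of $X$ form a basis of the first homology of the free group $F_+/\nc\tau$. So they agree, modulo commutators, with a free basis. Now $J_+$ maps onto $F_+/\nc\tau$, because $\tau$ is a weight element of $H^*$. Hence there are $k_i\in J_+'\subset K_+'$ for which the $r_ik_i$ map to a free basis. Replace $r_i$ by $r_ik_i$. The splitting is still lifted, and $\tau$ normally generates $\pi_1X$. Then treat $Y$ in the same way.

Now (1) holds, and (3) follows from Lemma \ref{lift}. The group $P$ is the fiber product of $G_X$ and $G_Y$ over $\Pi_2$, so it contains $\tau=(\tau,\tau)$. The kernels of its two projections commute, and each maps onto $P/\nc\tau$. So this quotient is abelian. It is trivial because $H_1(M)\cong H_1(X)\cong\Z$.
\end{proof}

\section{Cross-sections in $S^3$}

The manifold $M$ is $0$-surgery on a knot in a homology sphere. We will change the homology sphere to $S^3$ without changing $G_X$ or $G_Y$.

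The tool is \cite[Theorem 6.1]{FQ}: an immersion of a union of transverse pairs of framed spheres which is $\pi_1$-null and has algebraically trivial intersections is $s$-cobordant, rel boundary, to an embedding. Here \emph{$\pi_1$-null} means that loops in the image are null-homotopic in the ambient $4$-manifold. The next lemma adapts arguments of Freedman--Teichner \cite{FT} and Cochran--Friedl--Teichner \cite{CFT}.

\begin{lemma}\label{replace}
Let $X$ be a compact oriented $4$-manifold, and let $U\subset\partial X$ be a handlebody whose core circles bound generically immersed disks in $X$ with $c$ double points in all. Let $U_1$ be a homology handlebody with $\partial U_1=\partial U$. Suppose that for some $k\ge\max(2c,2)$ there is an isomorphism $\pi_1U/\gamma_k\cong\pi_1U_1/\gamma_k$ commuting with the maps from $\pi_1\partial U$.

Then $(\partial X\setminus U)\cup U_1$ bounds a $4$-manifold $X_1$ with the homology and fundamental group of $X$. The map to this group is unchanged on $\pi_1(\partial X\setminus U)$ and is trivial on $\pi_1U_1$.
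\end{lemma}

\begin{proof}
A regular neighborhood $\mathcal N$ of $U$ and the disks is obtained from the $4$-ball $\Delta=U\times I\cup(2\text{-handles})$ by $c$ plumbings. Each plumbing identifies neighborhoods of two parallel copies of co-cores. The boundaries of these $2c$ disks form an unlink $L\subset\partial\Delta\setminus U$.

Attach $0$-framed $2$-handles to $\Delta$ along $L$, and plumb the new handles together in pairs, once for each double point and with the appropriate sign. Call the result $\Omega$. The new cores and the old co-cores form $c$ embedded transverse pairs of spheres. Replacing their neighborhoods by $4$-balls turns $\Omega$ into $\mathcal N$.

The homology sphere $(\partial\Delta\setminus U)\cup U_1$ bounds a contractible manifold $\Delta_1$ \cite{Freedman}. By van Kampen's theorem, the groups of $\partial\Delta\setminus L$ and $\partial\Delta_1\setminus L$ agree modulo $\gamma_k$. So the longitudes of $L$ lie in $\gamma_k\pi_1(\partial\Delta_1\setminus L)$.

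We claim that $L$ bounds \emph{disjoint} immersed disks in $\Delta_1$. Suppose $j<2c$ of them have been found. The group of their complement is finitely generated, and is normally generated by $j$ meridians $m_i$. Its quotient by all the relations $[m_i,m_i^g]=1$ is a product of $j$ abelian normal subgroups. So the quotient is nilpotent of class at most $j$, and in particular finitely presented. Thus finitely many of the relations suffice, and these are realized by finger moves of the disks through themselves. The next component of $L$ is now null-homotopic in the complement, proving the claim.

Form $\Omega_1$ from $\Delta_1$ just as $\Omega$ was formed from $\Delta$. Its boundary is $(\partial\mathcal N\setminus U)\cup U_1$. Its group is free of rank $c$, and $\pi_1(\partial\mathcal N\setminus U)$ maps to it exactly as to $\pi_1\mathcal N$. The disjoint disks and the new cores give immersed transverse pairs forming a hyperbolic basis of $H_2(\Omega_1)$. They are $\pi_1$-null, because the disks are disjoint and lie in $\Delta_1$. After adding local kinks, they are framed and have algebraically trivial intersections. Apply \cite[Theorem 6.1]{FQ} and replace the embedded pairs by $4$-balls. We obtain a manifold $\mathcal N_1$ with the boundary and group of $\Omega_1$ and the homology of $\mathcal N$. Put $X_1=(X\setminus\mathcal N)\cup\mathcal N_1$. The conclusions follow from the van Kampen and Mayer--Vietoris theorems.
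\end{proof}

\noindent{\bf Definition.} A knot $K\subset S^3$ \emph{carries} the splitting of Theorem \ref{split} if $M_K$ bounds two homology circles, with groups $G_X$ and $G_Y$, so that the induced map $(\phi_X,\phi_Y):\pi_1M_K\to G_X\times G_Y$ has image $P$ and takes a meridian to $\tau$.

\smallskip
\noindent\emph{Note.} Attaching a $2$-handle along the meridian turns each homology circle into a contractible manifold bounded by $S^3$, which is a $4$-ball \cite{Freedman}. The co-cores are slice disks for $K$. Their union is a $2$-knot with group $G_X*_PG_Y=\Pi_2$.

\begin{theorem}\label{carry}
Some knot $K_0\subset S^3$ carries the splitting.
\end{theorem}

\begin{proof}
Integral surgery on a curve in $M$ representing $\tau$ gives a homology sphere $\Sigma$. The dual knot $K^*$ has meridian $\tau$. Choose a Heegaard splitting $\Sigma=U\cup U^*$ of genus $g\ge2$, with $U$ a thin neighborhood of a wedge of circles missing $K^*$. Pushing a circle across $K^*$ multiplies its image in $P$ by any chosen conjugate of $\tau^{\pm1}$. As $\tau$ is a weight element, after an isotopy of the splitting we may assume that $\pi_1U\to P$ is trivial. The cores of $U$ then bound immersed disks in $X$ and in $Y$. Fix such disks, and take $k$ large enough for Lemma \ref{replace} on both sides.

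Regard $U^*$ as a ball with $g$ $1$-handles, so that $U$ is the exterior of a framed string link in a homology ball. By Stallings' theorem \cite{Stallings}, its meridians identify the lower central quotients of $\pi_1U$ with those of a free group $F_g$. Conjugating each meridian by its longitude defines an automorphism of $F_g/\gamma_{k+1}$ which fixes the product of the generators. Habegger and Lin \cite{HL} show that every automorphism which conjugates each generator and fixes their product comes from a string link in the standard ball. The automorphism determines each longitude modulo $\gamma_k$, up to a power of its meridian, and that power is adjusted by the framing.

Let $U_1$ be the exterior of this framed string link. The meridians and longitudes generate $\pi_1\partial U$, so $U_1$ satisfies the hypothesis of Lemma \ref{replace}. In $U_1\cup U^*=S^3$ the knot $K^*$ becomes a knot $K_0$ with $M_{K_0}=(M\setminus U)\cup U_1$. Apply the lemma to $X$ and to $Y$.
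\end{proof}

\section{Extending unitary representations}

Let $\overline\Gamma=\varprojlim\,(\Gamma/\gamma_k\Gamma)\otimes\Q$ denote the Malcev completion. The next lemma combines the degree argument of Gerstenhaber and Rothaus \cite{GR} with the systems of equations in Levine's algebraic closure \cite{Levine}.

\begin{lemma}\label{unitary}
Let $i:Q_0\to Q$ be a homomorphism of finitely generated groups whose image normally generates $Q$, and let $\lambda:Q_0\to F$ be a homomorphism to a finitely generated free group. Suppose the composite $Q_0\to F\to\overline F$ extends over $Q$. Then for every $\sigma:F\to U(d)$, the representation $\sigma\lambda$ extends over $Q$.
\end{lemma}

\begin{proof}
Every unitary matrix is the value at $t=1$ of $(1+tA)^2(1-tA)^{-2}$ for some skew-Hermitian $A$. So there is a family $\sigma_t:F\to U(d)$, rational in $t\in\R$ and without poles, with $\sigma_0$ trivial and $\sigma_1=\sigma$.

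Let $q_1,\dots,q_m$ generate $Q$. Write $q_j=w_j(q)$, where $w_j$ is a product of conjugates of elements of $Q_0$ by words in the $q$'s. Evaluating the elements of $Q_0$ by $\sigma_t\lambda$ gives real algebraic sets
\[
V_0\subset V\subset\R\times U(d)^m .
\]
Here $V$ consists of the solutions $(t,x)$ of $x_j=w_j(x)$, and $V_0$ of those for which $q_j\mapsto x_j$ is a representation extending $\sigma_t\lambda$. At $t=0$ each $w_j$ is identically $1$. By compactness and the implicit function theorem, the part of $V$ over a small interval about $0$ is a single analytic arc $x(t)$. Its Taylor series is the only formal solution with $x(0)=1$.

The Taylor expansion of $\sigma_t$ maps $F$ to the group of unitary power series with constant term $1$. This group is an inverse limit of uniquely divisible nilpotent groups, so the map extends to $\overline F$. By hypothesis we obtain a formal representation of $Q$ extending $\sigma_t\lambda$. It is a formal solution, hence the Taylor series of $x(t)$. Therefore the arc lies in $V_0$.

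The Zariski closure $C\subset V_0$ of this semialgebraic arc is a real algebraic curve. It has an even number of half-branches at every point \cite{Sullivan}, so it is a locally finite mod $2$ cycle. The projection $C\to\R$ is proper, and it has degree $1$ mod $2$, as one sees near $t=0$. So it is onto, and a point over $t=1$ is the required extension.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{theorem}\label{main}
There are a finitely presented group $G$ with unsolvable word problem and an algorithm which converts a word $w$ into a diagram of a topologically slice knot $K_w\subset S^3$, so that $K_w$ is doubly slice if and only if $w=1$ in $G$. In particular, it is undecidable whether a knot is doubly slice.
\end{theorem}

We first record some standard homology. Suppose two slice disks for $K$, with exteriors $X_1$ and $Y_1$, form a $2$-knot with trivial Alexander module. Pass to infinite cyclic covers and use rational coefficients. By Milnor duality \cite{MilnorC}, the cover of $X_1\cup Y_1$ has $H_1=H_2=0$. So the Mayer--Vietoris sequence gives
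\begin{equation}\label{MV}
H_1(\widetilde M_K)\cong H_1(\widetilde X_1)\oplus H_1(\widetilde Y_1),\qquad H_2(\widetilde X_1)=H_2(\widetilde Y_1)=0 .
\end{equation}
For the second statement, note that the deck transformation $t$ acts trivially on $H_2(\widetilde M_K)$, while $t-1$ is invertible on the other two groups. By duality the two summands of $H_1$ have equal dimension. By Stallings' theorem \cite{Stallings}, the Malcev completion of $(\pi_1X_1)'$ is that of the free group on any set of elements giving a basis of $H_1(\widetilde X_1)$.

We also use three properties of the von Neumann invariant $\rho^{(2)}$.
\begin{enumerate}
\item[(a)] $\rho^{(2)}(M_K,\phi)=0$ if $\phi$ extends over a slice disk exterior and its target is poly-(torsion-free abelian) \cite[Theorem 4.2]{COT}.
\item[(b)] There is a bound $C(K)\ge|\rho^{(2)}(M_K,\phi)|$, valid for all $\phi$ and computable from a diagram of $K$ \cite{Cha}.
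\item[(c)] Let $K$ be obtained from $K_0$ by infection with $J$ along curves $\eta_i$. If $\phi$ has torsion-free target and is abelian on each copy of the exterior of $J$, it induces a homomorphism $\phi_0$ on $\pi_1M_{K_0}$, and
\[
\rho^{(2)}(M_K,\phi)=\rho^{(2)}(M_{K_0},\phi_0)+\#\{i:\phi(\eta_i)\ne1\}\cdot\rho_0(J).
\]
Here $\rho_0(J)$ is the average of the signature function \cite[Lemma 2.3]{CHL}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The knot.} Apply Theorems \ref{family}, \ref{split} and \ref{carry} to $w$, and let $N_0=(\pi_1M_{K_0})'$. The subgroup $\ker\phi_Y\subset N_0$ maps onto $\ker(G_X\to\Pi_2)$, which spans $H_1(G_X';\Q)$ because $\Pi_2'$ is perfect. So we can choose $a_1,\dots,a_g\in\ker\phi_Y$ giving a basis of $H_1(G_X';\Q)$. Similarly choose $b_1,\dots,b_g\in\ker\phi_X$ giving a basis of $H_1(G_Y';\Q)$. By \eqref{MV}, together they form a basis of $H_1(N_0;\Q)$.

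Represent the commutators $[a_i,b_j]$ by curves $\eta_{ij}\subset S^3\setminus K_0$ forming an unlink in $S^3$. Let $J$ be a connected sum of trefoils with $\rho_0(J)>C(K_0)$. Define $K=K_w$ by infecting $K_0$ with $J$ along every $\eta_{ij}$. That is, a neighborhood of each curve is replaced by the exterior of $J$, with the meridian of $J$ parallel to the curve.

The $\eta_{ij}$ are null-homotopic on both sides, and a knot exterior has the lower central quotients of a solid torus. By Lemma \ref{replace}, $K$ also carries the splitting. So $K$ is slice, and is a cross-section of a $2$-knot with group $\Pi_2$.

\emph{The construction is effective.} A triangulation of $Z_2$ is computed directly from $w$. Each later choice consists of finite data: a splitting of a subdivision of $Z_2$, with $\tau$, $\lambda_X$ and $\lambda_Y$; the handlebody, immersed disks and string link of Theorem \ref{carry}; and the $a_i$, $b_j$ and $\eta_{ij}$. The conditions on these data are homology computations, equalities in finitely presented groups, and PL homeomorphisms, all of which have finite certificates. We have shown that suitable data exist whether or not $w=1$, so an exhaustive search finds them. The manifolds supplied by Lemma \ref{replace} need not be computed.

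\emph{Suppose $w=1$.} Then $\Pi_2\cong\Z$. A $2$-knot with group $\Z$ is unknotted \cite[Theorem 11.7A]{FQ}, so $K$ is doubly slice.

\emph{Suppose $w\neq1$.} Since $\rho(\tau)^{15}=1$, Theorem \ref{family} gives a nontrivial homomorphism $\rho:\widehat\Pi\to\mathcal U$, where $\mathcal U$ is a quotient of some $\prod_iU(d_i)$. The free group $\lambda_X(\widehat G_X)$ maps onto the nontrivial perfect group $\widehat\Pi$, so $g\ge2$.

Assume that $K$ is doubly slice, by disks with exteriors $X_1$ and $Y_1$. Put $N_K=(\pi_1M_K)'$ and $N=(\pi_1X_1)'$. By \eqref{MV}, $\overline N$ is the completion of a free group of rank $g$.

We claim that every $\eta_{ij}$ dies in $\overline N$. Let $N_k$ be the kernel of $N\to(N/\gamma_kN)\otimes\Q$. Suppose that all the $\eta_{ij}$ lie in $N_k$, as they do for $k=1$. The group of each copy of the exterior of $J$ is normally generated by its meridian. So it maps into $N_k$, and has abelian image in $\pi_1X_1/N_{k+1}$. This quotient is poly-(torsion-free abelian). By (a), (b), (c) and the choice of $J$, no $\eta_{ij}$ survives in it. The claim follows by induction.

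Thus $N_K\to\overline N$ factors through the collapse $N_K\to N_0$, and $[a_i,b_j]=1$ in $\overline N$. Hence $a_i\wedge b_j=0$ in $\Lambda^2H_1(N;\Q)$. The $a$'s and $b$'s span $H_1(N;\Q)$, which has dimension $g\ge2$. So one of the two sets vanishes there, and the other is a basis. The same holds for $Y_1$, and by \eqref{MV} the vanishing sets are different for the two sides. Name the sides so that the $b$'s vanish for $X_1$.

Then $\overline N$ is freely generated by the $a$'s. The $b$'s are central in it, hence trivial. The same description applies to $\overline{G_X'}$, so there is an isomorphism $\overline N\cong\overline{G'_X}$ compatible with the maps from $N_K$. Composing with the completion of $\lambda_X$ gives a map $N\to\overline F$ which extends $\lambda_X\phi_X:N_K\to F$. It is invariant under conjugation by $\tau^{15}$, because this is true on $N_K$, whose image generates $\overline N$.

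Write $Q_0$, $Q_X$ and $Q_Y$ for $\widehat{\pi_1M_K}$, $\widehat{\pi_1X_1}$ and $\widehat{\pi_1Y_1}$. We have shown that $\lambda_X\phi_X:Q_0\to F$ extends to a map $Q_X\to\overline F$. In the same way $\lambda_Y\phi_Y$ extends to $Q_Y\to\overline F$. The union of the two disks has group $\Z$, so the pushout $Q_X*_{Q_0}Q_Y$ is trivial. In particular, $Q_0$ normally generates both $Q_X$ and $Q_Y$.

Lift $F\to\widehat\Pi\to\mathcal U$ to representations $\sigma_i:F\to U(d_i)$. Apply Lemma \ref{unitary} to each $\sigma_i$ on both sides, and project to $\mathcal U$. This gives homomorphisms $Q_X\to\mathcal U$ and $Q_Y\to\mathcal U$. On $Q_0$ both restrict to the composite
\[
Q_0\longrightarrow\widehat\Pi\overset{\rho}{\longrightarrow}\mathcal U,
\]
which is nontrivial because the first map is onto. So they define a nontrivial homomorphism on the trivial pushout, a contradiction.
\end{proof}

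The words which are nontrivial in $G$ cannot be recursively enumerated, so the proof also gives:

\begin{scholium}
No recursively enumerable collection of computable obstructions to double sliceness is complete, even among cross-sections of $2$-knots with trivial Alexander module.\qed
\end{scholium}

\end{document}
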